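\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Smoothing for degenerate hypersurfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a smooth hypersurface in $\R^4$ meets every slab of thickness $w$ in a set of measure $O(w^{1/h})$, where $h\ge2$. We prove that averaging over it maps $L^p$ to $L^p_s$ for all $s<\min\{1/h,1/p,1-1/p\}$. Hence the optimal order of smoothing on $L^2$ is also the optimal order on $L^p$ for $h/(h-1)\le p\le h$, a range that cannot be enlarged in general. No convexity, homogeneity or analyticity is assumed. The proof rests on a decomposition of polynomial graphs into a small number of curved pieces.
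\end{abstract}

\maketitle

\section{Introduction}
The smoothing effect on $L^p$ of averaging over a hypersurface is classical when the Gaussian curvature does not vanish \cite{Mi,Pe}. Without curvature, the gain on $L^2$ is still the decay rate of the Fourier transform of the measure. The difficulty is to decide how much of this gain survives when $p\ne2$.

Sharp results are known for plane curves of finite type \cite{Se,Ch}, for classes of convex hypersurfaces \cite{ISS}, and under hypotheses on a Newton polyhedron or a resolution of singularities \cite{Gr1,Gr2}. Oh \cite{Oh} proved local smoothing for all hypersurfaces of finite type, in a range depending on the type. The idea that the $L^p$ theory should be governed by the mass lying near a hyperplane is due to Iosevich and Sawyer \cite{IS}, who formulated it for maximal averages. That version was established in $\R^3$ by Ikromov, Kempe and M\"uller \cite{IKM}. See \cite{LLOO} for recent progress, and \cite{IT} for hypersurfaces in $\R^4$ with zero Gaussian curvature.

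Li and Yang \cite{LY} proved decoupling for all smooth hypersurfaces in $\R^4$. They work at a fixed scale with an arbitrary polynomial of bounded degree, and we adopt this point of view. Where they cut the graph into many flat boxes, we cut it into very few curved pieces. This gives a sharp smoothing estimate for general hypersurfaces in $\R^4$ (see Theorem \ref{thm:main}), without any decoupling inequality.

\subsection{Formulation of smoothing}
Let $S\sub\R^4$ be a smooth hypersurface with surface measure $\sigma$, and let $\psi\in C_c^\infty(S)$. We study the operator
\[
Af=f*(\psi\sigma).
\]
We write $L^p_s$ for the Bessel potential space, and $p'$ for the exponent dual to $p$.

\begin{defn}
We say that $S$ satisfies the slab condition of order $h$ if
\[
\sigma(\{y\in S:\dist(y,H)\le w\})\le Cw^{1/h}
\]
for all affine hyperplanes $H$ and all $w>0$, with $C$ independent of $H$ and $w$. The height $h(S)$ is the infimum of all such $h$.
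\end{defn}

It is well known that a condition of this kind is necessary.

\begin{prop}\label{prop:nec}
Let $\psi\ge0$, $1<p<\infty$ and $0<s<1$. If $A:L^p\to L^p_s$, then $\psi\sigma$ gives mass $O(w^s)$ to every slab of thickness $w$.
\end{prop}

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $S\sub\R^4$ be a smooth hypersurface satisfying the slab condition of order $h\ge2$. Then $A:L^p\to L^p_s$ whenever $1<p<\infty$ and
\[
s<\min\Big\{\frac1h,\frac1p,\frac1{p'}\Big\}.
\]
\end{thm}

Interpolating the $L^2$ estimate with the trivial $L^\infty$ estimate would give only $s<2/(hp)$ for $p\ge2$. For the cylinder over the curve $(t,t^m)$ we have $h=m$, and none of the three numbers in the minimum can be increased \cite{Se,Ch}. By taking cylinders, the theorem also applies in $\R^2$ and $\R^3$.

The statement is false in higher codimension. The moment curve in $\R^4$ satisfies the slab condition of order $4$, but its gain on $L^p$ is at most $\frac14(\frac12+\frac1p)$ for $p\ge2$; see \cite{BGHS}.

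\begin{cor}\label{cor:exact}
Let $S\sub\R^4$ be compact and without boundary, let $\psi=1$, and suppose that $2\le h=h(S)<\infty$. Then for every $p\in[h',h]$,
\[
\sup\{s: A\text{ maps }L^p\text{ to }L^p_s\}=1/h.
\]
\end{cor}

\begin{cor}\label{cor:improving}
Under the assumptions of Theorem \ref{thm:main}, $A:L^p\to L^q$ whenever $(1/p,1/q)$ lies in the interior of the convex hull of
\[
(0,0),\quad(1,1),\quad\Big(\frac2{h+1},\frac1{h+1}\Big),\quad\Big(\frac h{h+1},\frac{h-1}{h+1}\Big).
\]
\end{cor}

This is the region for the curve $(t,t^m)$ with $m=h$ \cite{RS}, so it is again optimal in terms of $h$.

\subsection{Decomposition for polynomials}\label{sec:poly}
Fix $h\ge2$, $d\ge 3h$ and $\eps\in(0,1/2)$. For small $\delta>0$ put $K=\lceil\delta^{-\eps}\rceil$. We write $x\lea y$ if $x\le C'K^Cy$, where \emph{$C$ depends only on $h$} and $C'$ is independent of $\delta$. The letter $\ell$ always denotes an affine function.

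\begin{defn}\label{defn:adm}
A polynomial $P$ on $\R^3$ of degree at most $d$ is admissible at scale $\delta$ if the following hold on $[-2,2]^3$.
\begin{enumerate}
\item[(i)] All derivatives of $P$ are $O(1)$.
\item[(ii)] $|\{|P-\ell|\le w\}|\lea w^{1/h}$ for all $\ell$ and all $w\ge\delta$.
\item[(iii)] For some integer $2\le m\le3h$, we have $|\partial_i^mP|\gea1$ for $i=1,2,3$.
\end{enumerate}
For $E\sub[-1,1]^3$ we put $\mu(E)=\sup_\ell|\{y\in E:|P(y)-\ell(y)|\le\delta\}|$.
\end{defn}

\begin{thm}\label{thm:decomp}
Let $P$ be admissible at scale $\delta$. Up to a set of measure $O(\delta)$, the cube $[-1,1]^3$ is a disjoint union of $\lea1$ semialgebraic sets $E$ of complexity $O(1)$, each of which satisfies
\begin{equation}\label{eqn:key}
|E|^{h-2}\mu(E)^2\lea\delta.
\end{equation}
\end{thm}

Here is the idea. If a slab of thickness $\delta$ contains the proportion $1/k$ of $E$, then \eqref{eqn:key} says that $|E|^h\lea k^2\delta$. This would follow from (ii) if $E$ lay in a slab of thickness $k^2\delta$. A curved piece may instead need thickness $k^3\delta$ or $k^4\delta$. In that case we show that the slab contains a set much larger than $E$, because the slab condition bounds the effective degree of $P$. The volume gained exactly repays the extra thickness.

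The argument has no room to spare, and we have not been able to extend it to $\R^5$. We also do not obtain the endpoint $s=1/h$, or the sharp order of smoothing when $h(S)<2$.

Several ingredients are borrowed. Estimating pieces of a surface separately on $L^2$ and $L^\infty$ goes back to \cite{SS} and is the basic scheme of \cite{IS,IKM}. The reduction by Taylor expansion is taken from \cite{LY2}. The stationary set estimate of \cite{BGZZ} was used to relate slabs to Fourier decay in \cite{LLOO}. Lemma \ref{lem:tame} is in the spirit of \cite{YC}, and Lemma \ref{lem:remez} uses P\'olya's factorisation \cite{Po}.

\subsection{Outline of the paper}
In Section \ref{sec:reduction} we deduce the main results from Theorem \ref{thm:decomp}. In Section \ref{sec:cells} we construct the pieces. In Section \ref{sec:planar} we prove a thickening lemma in the plane. In Section \ref{sec:slabs} we prove \eqref{eqn:key}.

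\subsection{Notation}
\begin{enumerate}
\item The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $h,d,\eps,S,\psi$ and the constants in Definition \ref{defn:adm}, but never on $\delta$ or $\ell$. Any power of $\log(1/\delta)$ is $\lea1$.
\item The complexity of a semialgebraic set or function is the number and degree of the polynomials defining it. Their coefficients play no role. Bounded complexity is preserved by Boolean operations, projections, suprema and differentiation. A subset of a line of complexity $O(1)$ has $O(1)$ components.
\item We use two standard facts about polynomials $g$ of degree $O(1)$. If $|g|\le1$ on an interval of length $\rho$, then $|g^{(j)}|\lesssim\rho^{-j}$ there (Markov's inequality). If $|g|\le1$ on a subset of a convex body of comparable measure, then $|g|\lesssim1$ on the body \cite{BG}.
\end{enumerate}

\section{Reduction to polynomials}\label{sec:reduction}
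We use the following result of Basu, Guo, Zhang and Zorin-Kranich \cite[Theorem 1.1]{BGZZ}.

\begin{thm}\label{thm:BGZZ}
If $\Psi$ is a bounded semialgebraic function of complexity at most $\kappa$ on $[0,1]^n$, then
\[
\Big|\int_{[0,1]^n}e^{2\pi i\Psi}\Big|\le C_{n,\kappa}\sup_{c\in\R}|\{c\le\Psi\le c+1\}|.
\]
\end{thm}

The same holds with the cube replaced, on both sides, by a semialgebraic subset $E$ of bounded complexity. To see this, redefine $\Psi$ to be $\Lambda y_1$ outside $E$ and let $\Lambda\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:decomp}]
By a partition of unity and a rotation, we may assume that $\psi\sigma$ is the measure $b(y)\,dy$ on the graph of a smooth function $\phi$ over a small ball $\Omega\sub\R^3$, where $b\in C_c^\infty(\Omega)$. The slab condition gives
\begin{equation}\label{eqn:slab}
|\{y\in\Omega:|\phi-\ell|\le w\}|\lesssim w^{1/h}.
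\end{equation}
Suppose that $\phi-\ell$ vanishes to order at least $m$ at a point. Testing \eqref{eqn:slab} on small balls about that point gives $m\le3h$. Thus at each point the first non-zero Taylor term of degree at least two has degree $m\le3h$. Choose orthonormal coordinates on whose axes this term does not vanish. After a further partition of unity, $|\partial_i^m\phi|\gtrsim1$ on $\Omega$ for $i=1,2,3$.

Let $A_\lambda$ be the Littlewood--Paley piece of $A$ at a large frequency $\lambda$, and put $\delta=1/\lambda$. We claim that
\begin{equation}\label{eqn:claim}
\|A_\lambda\|_{L^h\to L^h}\lea\delta^{1/h}.
\end{equation}
Where $|\xi_4|\ll\lambda$, the multiplier and all its derivatives decay rapidly, by integration by parts. We may therefore assume that the frequency cutoff in $A_\lambda$ is supported where $|\xi_4|\sim\lambda$. Its kernel has $L^1$ norm $O(1)$.

Tile the support of $b$ by $O(K^3)$ cubes $y_0+K^{-1}[-1,1]^3$, and fix one. Let $P(y)$ be the Taylor polynomial of $\phi(y_0+y/K)$ of degree $d\ge\max\{3h,2/\eps\}$. It approximates this function to within $O(\delta^2)$ on $[-2,2]^3$. It is admissible, with factors $K^3$ in (ii) and $K^{-m}$ in (iii).

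Let $E$ be one of the sets in Theorem \ref{thm:decomp}. Let $A_{\lambda,E}$ be the part of $A_\lambda$ coming from $y_0+E/K$. Its norm on $L^\infty$ is $O(|E|)$. To bound its multiplier, write $b$ as the integral of its Fourier transform and replace $\phi$ by $P$. The error is $O(\delta)$, and the resulting phases have the form $-\xi_4(P-\ell)$. By Theorem \ref{thm:BGZZ}, the norm on $L^2$ is $O(\mu(E)+\delta)$. Interpolation and \eqref{eqn:key} give
\[
\|A_{\lambda,E}\|_{L^h\to L^h}^h\lesssim(\mu(E)+\delta)^2|E|^{h-2}\lea\delta.
\]
The exceptional set contributes $O(\delta)$ to the norm. Summing over the $\lea1$ pieces proves \eqref{eqn:claim}.

The norm on $L^{h'}$ is the same, and the norms on $L^1$ and $L^\infty$ are $O(1)$. Since $\eps$ is arbitrary, interpolation gives
\begin{equation}\label{eqn:dyadic}
\|A_\lambda\|_{L^p\to L^p}\lesssim_\eta\lambda^{-\min\{1/h,1/p,1/p'\}+\eta}\qquad\text{for all }\eta>0.
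\end{equation}
Summing over dyadic $\lambda$ proves the theorem.
\end{proof}

\begin{proof}[Proofs of Proposition \ref{prop:nec} and the corollaries]
If $A:L^p\to L^p_s$, then $|\widehat{\psi\sigma}(\xi)|\lesssim|\xi|^{-s}$, since $L^p$ multipliers are bounded. Take a Schwartz function $\chi\ge1_{[-1,1]}$. For a unit vector $\nu$, the slab $\{|y\cdot\nu-c|\le w\}$ has mass at most
\[
\int|\widehat\chi(t)|\,|\widehat{\psi\sigma}(t\nu/w)|\,dt\lesssim w^s.
\]
This proves Proposition \ref{prop:nec}, and with it the upper bound in Corollary \ref{cor:exact}. The lower bound follows from Theorem \ref{thm:main} applied with any order greater than $h(S)$.

Finally, the kernel of $A_\lambda$ is $O(\lambda)$. Interpolating this $L^1\to L^\infty$ bound with \eqref{eqn:dyadic} gives a negative power of $\lambda$ in the region of Corollary \ref{cor:improving}.
\end{proof}

\section{Regular cells}\label{sec:cells}

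\fbox{Notation} In this section all sets and functions are semialgebraic of complexity $O(1)$, unless stated otherwise.

\subsection{Tame functions}
We call a function \emph{tame} on an open set if it is $C^1$ there, and either vanishes identically or has constant sign and varies by at most a factor of $2$. A \emph{grid cube} is one of the $K^3$ open cubes of side $1/K$ into which $(0,1)^3$ divides.

\begin{lem}\label{lem:tame}
Given $O(1)$ functions on $(0,1)^3$, there is a set $B$ with $|B|\lesssim1/K$ such that all of them are tame on every grid cube not contained in $B$.
\end{lem}

\begin{proof}
First let $g$ be a continuous function without zeros on an interval $I$. It satisfies a non-trivial equation $\sum_ia_i(x)g(x)^i=0$ of degree $O(1)$. Choose a subinterval $I'$ with $|I'|\sim|I|$ at distance $\gtrsim|I|$ from the complex roots of all the non-zero polynomials $a_i$. On $I'$ each $|a_i|$ is comparable to a constant. At every point, two non-zero terms of the equation are comparable in size. Hence $\log|g|$ stays within $O(1)$ of a set of $O(1)$ numbers. By continuity, $|g|$ varies by a bounded factor on $I'$. In particular, if $|g'|>\Lambda|g|$ throughout $I$, then $|I|\lesssim1/\Lambda$.

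Let $B_0$ be the set where one of the given functions $g$ is not locally $C^1$, or satisfies $|\nabla g|>K|g|/10$. The first condition defines a null set. Applying the previous paragraph on lines parallel to the axes, we get $|B_0|\lesssim1/K$.

Let $B$ be the $2/K$-neighbourhood of $B_0$ in $(0,1)^3$. The boundary of $B_0$ lies in an algebraic hypersurface of degree $O(1)$, so $|B|\lesssim1/K$ by \cite{Wo}. A grid cube not contained in $B$ misses $B_0$, and Gronwall's inequality shows that each $g$ is tame on it.
\end{proof}

\subsection{Lipschitz cells}
A \emph{Lipschitz cell} is a set which, after a permutation of the coordinates, has the form
\[
\{\alpha_1<y_1<\beta_1,\ \ \alpha_2(y_1)<y_2<\beta_2(y_1),\ \ \alpha_3(y_1,y_2)<y_3<\beta_3(y_1,y_2)\},
\]
where the $\alpha_j,\beta_j$ are $C^1$ with gradients $O(1)$. The definition in the plane is analogous. Note that Definition \ref{defn:adm} is invariant under permutations of the coordinates.

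Paw\l ucki \cite{Pa} proved that every bounded open semialgebraic set is, up to a set of smaller dimension, a finite disjoint union of Lipschitz cells. His theorem holds over every real closed field. By the compactness theorem, the number and complexity of the cells are therefore bounded in terms of the complexity of the set.

We call a Lipschitz cell \emph{balanced} if $\beta_2-\alpha_2$ and $\beta_3-\alpha_3$ are at least $\delta^2$, and each varies by at most a factor of $2$.

\begin{lem}\label{lem:balanced}
Up to a set of measure $O(\delta^2\log(1/\delta))$, every subset of $[-1,1]^3$ is a disjoint union of $O(\log^2(1/\delta))$ balanced cells.
\end{lem}

\begin{proof}
Apply Paw\l ucki's theorem in $\R^3$. Split the base of each cell according to the dyadic size of $\beta_3-\alpha_3$, and apply the theorem in $\R^2$ to each part. Then split the $y_1$-intervals according to the dyadic size of $\beta_2-\alpha_2$. Discard the parts where one of these sizes is below $\delta^2$.
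\end{proof}

On a balanced cell we use the coordinates
\[
t_j=\frac{y_j-\alpha_j}{\beta_j-\alpha_j}\in(0,1),\qquad j=1,2,3.
\]
The Jacobian of this chart is constant up to a bounded factor. We use four vector fields:
\begin{align*}
X_3&=\partial/\partial y_3\ \text{ with $y_1,y_2$ fixed},&
X_2&=\partial/\partial y_2\ \text{ with $y_1,t_3$ fixed},\\
X_1&=\partial/\partial y_1\ \text{ with $t_2,t_3$ fixed},&
X_0&=\partial/\partial y_1\ \text{ with $y_2,t_3$ fixed}.
\end{align*}
The length of an arc of an integral curve is always measured in the variable being differentiated.

\subsection{Remez inequalities}

\begin{defn}
Let $X$ be one of these vector fields. We call $(g_0,\dots,g_D)$ a Remez list along $X$ on a grid cube if the following holds. Let $g$ be a linear combination of the $g_i$, let $\Gamma$ be an arc of an integral curve of $X$ in the cube, and let $0<s\le|\Gamma|$. If $|g|\le1$ at $2^D$ points of $\Gamma$ that are $s$-separated, then $|g|\lesssim(|\Gamma|/s)^D$ on $\Gamma$.
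\end{defn}

A measurable set $F\sub\Gamma$ contains $2^D$ points whose separation is $\gtrsim|F|$. So for a Remez list we have
\begin{equation}\label{eqn:remez}
\sup_\Gamma|g|\lesssim(|\Gamma|/|F|)^D\sup_F|g|.
\end{equation}

\begin{lem}\label{lem:remez}
Given $X$ and $(g_0,\dots,g_D)$, there are $O(1)$ functions such that $(g_0,\dots,g_D)$ is a Remez list along $X$ on every grid cube where these functions are tame.
\end{lem}

\begin{proof}
We induct on $D$. For $D=0$ it suffices that $g_0$ be tame. For $D\ge1$, take the $g_i$ together with the functions that the induction hypothesis provides for the two lists
\[
(g_1,\dots,g_D),\qquad\big(X(g_1/g_0),\dots,X(g_D/g_0)\big).
\]
The second list is set to zero wherever it is undefined.

If $g_0$ vanishes on the cube, the first list gives the result. Otherwise we may normalise so that $|g_0|\sim1$. Put $G=g/g_0$ and group the $2^D$ points into consecutive pairs. By the mean value theorem, $|XG|\lesssim1/s$ at $2^{D-1}$ points that are $s$-separated. The second list gives $|XG|\lesssim s^{-1}(|\Gamma|/s)^{D-1}$ on $\Gamma$, and we integrate.
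\end{proof}

\subsection{The decomposition}
We need one more family of functions. For a point $t$ of the chart and $\tau>0$, consider the points of the cell with chart coordinates $(t_1,s,t_3)$, where $|s-t_2|<1/(2K)$. Let $Z_\tau(t)$ be the union of the segments of length $\tau$ in the $y_3$-direction centred at these points. It is a band in a plane $y_1=\text{const}$. Put
\[
W_\tau(t)=\inf_\ell\sup_{Z_\tau(t)}|P-\ell|.
\]
Since $K$ and $\tau$ enter only as coefficients, $W_\tau$ has complexity $O(1)$.

\begin{defn}\label{defn:regular}
A regular cell is the part of a balanced cell that corresponds to a grid cube on which the following hold.
\begin{enumerate}
\item Each of the lists
\begin{gather*}
(1,y_3,P),\quad(1,y_2,y_3,P),\quad(1,y_1,y_3,P),\quad(1,y_1,y_2,y_3,P),\\
(1,\partial_3P),\quad(1,X_2y_3,X_2P)
\end{gather*}
is a Remez list along each of $X_0,\dots,X_3$.
\item The functions $X_2y_3$, $X_2^2y_3$, $\partial_3^jP$ $(2\le j\le d)$ and $W_{K^{-i}}$ $(1\le i\le2/\eps+2)$ are tame.
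\end{enumerate}
\end{defn}

\begin{prop}\label{prop:cover}
Up to a set of measure $O(\delta)$, the cube $[-1,1]^3$ is a disjoint union of $\lea1$ sets of complexity $O(1)$, each contained in a regular cell.
\end{prop}

\begin{proof}
Given a set, split it into balanced cells by Lemma \ref{lem:balanced}. On each cell, apply Lemma \ref{lem:tame} to the functions required by Definition \ref{defn:regular} and Lemma \ref{lem:remez}. For each grid cube, keep the part outside $B$; if non-empty, it lies in a regular cell. The image of $B$ has complexity $O(1)$ and occupies the proportion $O(1/K)$ of the cell. Repeat the procedure on each of these images.

Start from $[-1,1]^3$ and stop after $\lceil2/\eps\rceil$ rounds. The number of rounds is independent of $\delta$, so all complexities remain $O(1)$. We have kept $O(K^3\log^{O(1)}(1/\delta))$ sets. What remains or was discarded has measure $O(\delta^2\log^{O(1)}(1/\delta))=O(\delta)$.
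\end{proof}

\section{Thickening in the plane}\label{sec:planar}
The next lemma shows that a planar sublevel set gains a factor $T$ in area when its level is raised by $T^{2h}$.

\begin{lem}\label{lem:planar}
Let $I$ be an interval of length $r$. Let $c\in C^2(I)$ satisfy $|c'|\lesssim1$, and suppose that $c''$ is either identically zero, or has constant sign and varies by at most a factor of $2$. Put
\[
Z=\{(x,z):x\in I,\ |z-c(x)|\le\tau/2\}.
\]
Let $g$ be a polynomial of degree at most $d$ whose derivatives of order at least two are $O(1)$ on $Z$. Assume that
\[
|g|\le v\text{ on }Z,\qquad(r^2\tau)^h\le v,\qquad\tau^{3h}\le v.
\]
If $T\ge1$ and $T^{2h}v\le1$, then there is a set $Z'$ with $|Z'|\gtrsim T|Z|$ such that:
\begin{enumerate}
\item[(a)] $|g|\lesssim T^{2h}v$ on $Z'$;
\item[(b)] the oscillation of any affine function on $Z\cup Z'$ is $O(T)$ times its oscillation on $Z$;
\item[(c)] $Z'$ lies within distance $O((T^{2h}v)^{1/(4h)})$ of $Z$.
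\end{enumerate}
\end{lem}

\begin{proof}
Let $Z^T$ be the band with $\tau$ replaced by $T\tau$.

\smallskip
\fbox{Case $\tau\le r^2$}
\smallskip

Here $\tau^{2h}\le v$, so $(T\tau)^{2h}\le T^{2h}v\le1$. Take $Z'=Z^T$, which satisfies (b) and (c). Write $g=\sum_jA_j(x)(z-c(x))^j$. Markov's inequality gives $|A_j|\lesssim v\tau^{-j}$, so the terms with $j\le2h$ are $O(T^{2h}v)$ on $Z'$. For $j>2h$ we use $|A_j|\lesssim1$ and $(T\tau)^j\le(T\tau)^{2h}$. This proves (a).

\smallskip
\fbox{Case $\tau>r^2$}
\smallskip

Put $R=r+\tau$. Then $Z$ has diameter $O(R)$ and $R^{4h}\lesssim v$. Let $g_0$ be the Taylor polynomial of $g$ of degree $D=\lfloor4h\rfloor$ at a point of $Z$. Then $|g_0|\lesssim v$ on $Z$, and $|g-g_0|\lesssim T^{2h}v$ within distance $O(T^{1/2}R)$ of $Z$. The set $Z'$ will lie within this distance. So (c) will hold, and it suffices to prove (a) for $g_0$.

Put $\kappa=\tau+r^2\sup|c''|$, so that $\kappa\lesssim R$. Let $\Pi\supseteq Z$ be the parallelogram over $I$ consisting of the points within vertical distance $\kappa$ of the chord of $c$. The convex hull of $Z$ has area $\gtrsim|\Pi|$. Hence (b) holds for any $Z'$ contained in an $O(T)$-dilate of $\Pi$. We claim that
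\begin{equation}\label{eqn:secant}
\sup_\Pi|g_0|\lesssim(\kappa/\tau)^{D/2}v.
\end{equation}
If $\kappa\le2\tau$, this holds because $|Z|\sim|\Pi|$. Otherwise map $\Pi$ affinely to $[0,1]\times[-1,1]$. The curve now has $c(0)=c(1)=0$ and $|c''|\sim1$, and the band has thickness $\theta=\tau/\kappa$.

Consider the chord from $(0,0)$ to $(x,c(x))$, where $1/2\le x\le1$. It stays in the band for a length $\gtrsim\theta$ next to each of its endpoints. Apply Lagrange interpolation on the chord, with $D+1$ nodes shared as evenly as possible between these two segments and equally spaced in each. At most $\lfloor D/2\rfloor+1$ nodes lie in either segment, so $|g_0|\lesssim\theta^{-D/2}v$ on the chord. The slopes of these chords fill an interval of length $\gtrsim1$, so their union has area $\gtrsim1$. This proves \eqref{eqn:secant}.

If $T\le\kappa/\tau$, take $Z'=Z^T$ and write $g_0=\sum_jA_j(x)(z-c(x))^j$. Markov's inequality on $Z$ and on $\Pi$ gives
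\[
|A_j|\lesssim v\tau^{-j},\qquad|A_j|\lesssim(\kappa/\tau)^{D/2}v\kappa^{-j}.
\]
Use the first bound for $j\le D/2$ and the second for $j>D/2$. In both cases $|A_j|(T\tau)^j\lesssim T^{D/2}v$.

If $T>\kappa/\tau$, let $Z'$ be the concentric dilate of $\Pi$ by the factor $(T\tau/\kappa)^{1/2}$. Its area is $2Tr\tau$, and \eqref{eqn:secant} again gives $|g_0|\lesssim T^{D/2}v$ on $Z'$. Since $D/2\le2h$, the lemma follows.
\end{proof}

\section{Slabs in a regular cell}\label{sec:slabs}
The inequality \eqref{eqn:key} passes to subsets. By Proposition \ref{prop:cover}, Theorem \ref{thm:decomp} therefore follows from the next proposition.

\begin{prop}\label{prop:regular}
If $P$ is admissible, then every regular cell $E$ satisfies \eqref{eqn:key}.
\end{prop}

\fbox{Notation} The variable $y_1$ ranges over an interval $I$ of length $a$ on $E$. A \emph{slice} is the part of $E$ with $y_1$ fixed, and a \emph{fibre} is the part with $y_1,y_2$ fixed. The slices have extent $\sim r$ in $y_2$, and the fibres have length $\sim\rho$, where $\rho\ge\delta^2/K$. Thus $|E|\sim ar\rho$. For $J\sub I$, we write $E_J$ for the union of the slices over $J$.

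Fix $\ell$, and put $L=P-\ell$ and $F=\{y\in E:|L(y)|\le\delta\}$. We may assume that $|F|\ge\delta$. Writing $|F|=|E|/k$, we must show that
\begin{equation}\label{eqn:goal0}
|E|^h\lea k^2\delta.
\end{equation}

\subsection{Propagating the bound on $L$}
\mbox{}\smallskip

\underline{Step 1: Along the fibres.}\smallskip

By dyadic pigeonholing, there are numbers $k_0,k_1,k_2\ge1$ with $k_0k_1k_2\lea k$ and a set $J_0\sub I$ of measure $\gtrsim a/k_2$ with the following property. In each slice over $J_0$, a proportion $\gtrsim1/k_1$ of the fibres meet $F$ in a proportion $\gtrsim1/k_0$ of their length.

Put $u=k_0^2\delta$. On a fibre, $L$ lies in the span of $(1,y_3,P)$. By \eqref{eqn:remez}, we have $|L|\lesssim u$ on the selected fibres. Markov's inequality then gives $|\partial_3^jL|\lesssim u\rho^{-j}$ on them. For $j\ge2$ the function $\partial_3^jL=\partial_3^jP$ is tame. Hence
\begin{equation}\label{eqn:vertical}
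|\partial_3^jP|\lesssim u\rho^{-j}\ \text{ on }E\quad(j\ge2),\qquad\text{and}\qquad\rho^{3h}\lea u,
\end{equation}
where the second bound comes from (iii) of Definition \ref{defn:adm}.

\smallskip
\underline{Step 2: Along vertical planes.}\smallskip

Along $X_2$, the function $L$ lies in the span of $(1,y_2,y_3,P)$, and $\partial_3L$ lies in the span of $(1,\partial_3P)$. By \eqref{eqn:remez}, every slice over $J_0$ satisfies
\begin{equation}\label{eqn:slice}
|L|\lesssim k_1^3u,\qquad|\partial_3L|\lesssim k_1u/\rho.
\end{equation}
The set of $y_1$ for which these bounds hold on the whole slice is semialgebraic of complexity $O(1)$. It therefore contains an interval $J$ with $|J|\gtrsim|J_0|$. We may take $k_2=a/|J|$.

We claim that we may also assume
\begin{equation}\label{eqn:long}
|J|\gtrsim\min\{a,r\}.
\end{equation}
Suppose that $|J|<c_1\min\{a,r\}$, where $c_1$ is a small constant. Choose an interval $J'$ of length $c_1\min\{a,r\}$ with $J\sub J'\sub I$. Let $M$ be the middle third of the $y_2$-range of one slice over $J$. The boundaries of $E$ are Lipschitz, so $M$ lies in the $y_2$-range of every slice over $J'$.

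Along $X_0$ the variable $y_2$ is fixed, so $L$ lies in the span of $(1,y_1,y_3,P)$. By \eqref{eqn:remez}, the bounds \eqref{eqn:slice} hold above $J'\times M$ with $k_1$ replaced by $k_1|J'|/|J|$. Applying \eqref{eqn:remez} along $X_2$ extends them to all of $E_{J'}$. Now replace $(J,k_1,k_2)$ by $(J',k_1|J'|/|J|,a/|J'|)$. The product $k_1k_2$ is unchanged, which proves the claim.

\smallskip
\underline{Step 3: Along the whole cell.}\smallskip

Put
\[
v=k_1^3u,\qquad w=k_2^4v.
\]
Each $X_2$-curve in $E_J$ has length $\sim r$, and $|L|\lesssim v$ on it. By the mean value theorem, $|X_2L|\lesssim v/r$ at four points whose separation is $\gtrsim r$. Since $X_2L$ lies in the span of the Remez list $(1,X_2y_3,X_2P)$, this bound holds throughout $E_J$.

We now apply \eqref{eqn:remez} along $X_1$ to $L$, $\partial_3L$ and $X_2L$, with $D=4$, $1$ and $2$ respectively. This gives
\begin{equation}\label{eqn:cell}
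|L|\lesssim w,\qquad|\partial_3L|\lesssim k_1k_2u/\rho,\qquad|X_2L|\lesssim k_2^2v/r\qquad\text{on }E.
\end{equation}
To prove \eqref{eqn:goal0}, it remains to show that
\begin{equation}\label{eqn:goal}
|E|^h\lea k_1^2k_2^2u.
\end{equation}
Applying (ii) directly to \eqref{eqn:cell} would give $k_1^3k_2^4u$. We recover the factors $k_1$ and $k_2^2$ by two successive thickenings.

\subsection{Vertical thickening}
If $v\ge1$, then \eqref{eqn:vertical} gives $|E|^h\lesssim\rho^h\lea u^{1/3}\le k_1^2u$, and we are done. So assume $v<1$.

Put $T_1=k_1^{1/h}$. By \eqref{eqn:vertical}, we have $(T_1\rho)^{3h}\lea v<1$. Let $\tau$ be the largest number of the form $K^{-i}$, $i\ge1$, with $\tau\le T_1\rho$. Then $i\le2/\eps+2$, and
\begin{equation}\label{eqn:tau}
\tau\gea T_1\rho,\qquad\tau^{3h}\lea v.
\end{equation}
Let $y_3=c(y_1,y_2)$ be the graph of the midpoints of the fibres of $E$. For $s\in I$, let $Z_s$ be the band $|y_3-c(s,y_2)|\le\tau/2$ over the $y_2$-range of the slice $y_1=s$. It lies in $[-\frac32,\frac32]^3$.

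Expand $L$ in powers of $y_3-c$ on $Z_s$. By \eqref{eqn:vertical}, the terms of order $2\le j\le3h$ are $O(T_1^{3h}u)=O(v)$. The terms of order $j>3h$ are $O(\tau^{3h})$, and hence $\lea v$. By \eqref{eqn:slice} and \eqref{eqn:cell}, the linear term is $O(T_1k_1u)=O(v)$ if $s\in J$, and $O(k_2v)$ for every $s\in I$. Using \eqref{eqn:slice} and \eqref{eqn:cell} again along the central curve, we obtain
\begin{align}
&|L|\lea v\ \text{ on }Z_s&&(s\in J),\label{eqn:J}\\
&|L|\lea w\ \text{ on }Z_s,\qquad\operatorname{osc}_{Z_s}L\lea k_2^2v&&(s\in I).\label{eqn:I}
\end{align}
By \eqref{eqn:J} and (ii),
\begin{equation}\label{eqn:first}
(|J|r\tau)^h\lea v.
\end{equation}
If $k_2\lea1$, this reads $k_1|E|^h\lea v$, which is \eqref{eqn:goal}. In view of \eqref{eqn:long}, we may therefore assume that $|J|\gtrsim r$. Then \eqref{eqn:first} gives
\begin{equation}\label{eqn:second}
(r^2\tau)^h\lea v.
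\end{equation}

\subsection{Planar thickening}
Suppose first that $w\ge1$. Since $r\tau=(r^2\tau)^{1/2}(\tau^3)^{1/6}$, the bounds \eqref{eqn:tau} and \eqref{eqn:second} give
\[
k_1|E|^h\lea(r\tau)^h\lea v^{2/3}\le v^{1/2}\le k_2^2v.
\]
This is \eqref{eqn:goal}. So assume $w<1$.

Each $Z_s$ equals $Z_\tau(t)$ for some $t$ in the grid cube of $E$. By \eqref{eqn:J}, we have $W_\tau(t)\lea v$ when $s\in J$. Since $W_\tau$ is tame, the same holds for all $s\in I$. Hence there is a number $v'$ with $v\le v'\lea v$, and for each $s\in I$ an affine function $\ell_s$, such that $g=P-\ell_s$ and $Z=Z_s$ satisfy the hypotheses of Lemma \ref{lem:planar} with $v'$ in place of $v$. Here we have used \eqref{eqn:tau}, \eqref{eqn:second} and the tameness of $X_2^2y_3$.

Let $c_0$ be a small constant. If $v'\ge c_0$, then $k_2^4\le1/v\lea1$, a case that has already been treated. Otherwise put
\[
T_2=\min\{k_2^{2/h},(c_0/v')^{1/(2h)}\}\ge1.
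\]
Since $k_2^4v<1$, we have $T_2\gea k_2^{2/h}$. Lemma \ref{lem:planar} gives a set $Z_s'$ of area $\gtrsim T_2r\tau$ in the plane $y_1=s$. By (c) and the choice of $c_0$, it lies in $[-2,2]^3$.

Write $L=(P-\ell_s)+(\ell_s-\ell)$. By (a), the first term is $\lea k_2^4v=w$ on $Z_s'$. The second term is affine. By \eqref{eqn:I}, it is $\lea w$ on $Z_s$ and has oscillation $\lea k_2^2v$ there. By (b) and $T_2\le k_2$, it is $\lea w$ on $Z_s'$ as well.

Thus $|L|\lea w$ on $Z_s'$ for every $s\in I$. Fubini's theorem and (ii) now give
\[
(aT_2r\tau)^h\lea w=k_1^3k_2^4u.
\]
The left-hand side is $\gea k_1k_2^2|E|^h$. This proves \eqref{eqn:goal}, and hence Proposition \ref{prop:regular} and Theorem \ref{thm:decomp}.\qed

\begin{thebibliography}{LLOO}

\bibitem[BGZZ]{BGZZ} S.~Basu, S.~Guo, R.~Zhang and P.~Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

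\bibitem[BGHS]{BGHS} D.~Beltran, S.~Guo, J.~Hickman and A.~Seeger, \emph{Sobolev improving for averages over curves in $\R^4$}, Adv. Math. 393 (2021).

\bibitem[BG]{BG} Yu.~Brudnyi and M.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

\bibitem[Ch]{Ch} M.~Christ, \emph{Failure of an endpoint estimate for integrals along curves}, in Fourier Analysis and Partial Differential Equations, CRC Press, 1995.

\bibitem[Gr1]{Gr1} M.~Greenblatt, \emph{$L^p$ Sobolev regularity of averaging operators over hypersurfaces and the Newton polyhedron}, J. Funct. Anal. 276 (2019).

\bibitem[Gr2]{Gr2} M.~Greenblatt, \emph{Hyperplane integrability conditions and smoothing for Radon transforms}, J. Geom. Anal. 31 (2021).

\bibitem[IKM]{IKM} I.~A.~Ikromov, M.~Kempe and D.~M\"uller, \emph{Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. 204 (2010).

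\bibitem[IT]{IT} I.~A.~Ikromov and G.~Toshpulatov, \emph{Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature}, arXiv:2602.18163.

\bibitem[IS]{IS} A.~Iosevich and E.~Sawyer, \emph{Maximal averages over surfaces}, Adv. Math. 132 (1997).

\bibitem[ISS]{ISS} A.~Iosevich, E.~Sawyer and A.~Seeger, \emph{On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. 79 (1999).

\bibitem[LLOO]{LLOO} J.~B.~Lee, J.~Lee, J.~Oh and S.~Oh, \emph{Maximal averages and non-transversality}, arXiv:2601.01880.

\bibitem[LY1]{LY2} J.~Li and T.~Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv:2110.08441.

\bibitem[LY2]{LY} J.~Li and T.~Yang, \emph{Decoupling for degenerate hypersurfaces}, arXiv preprint, July 2025.

\bibitem[Mi]{Mi} A.~Miyachi, \emph{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo 27 (1980).

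\bibitem[Oh]{Oh} S.~Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, arXiv:2501.00858.

\bibitem[Pa]{Pa} W.~Paw\l ucki, \emph{Lipschitz cell decomposition in o-minimal structures I}, Illinois J. Math. 52 (2008), 1045--1063.

\bibitem[Pe]{Pe} J.~C.~Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. 36 (1980).

\bibitem[Po]{Po} G.~P\'olya, \emph{On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. 24 (1922).

\bibitem[RS]{RS} F.~Ricci and E.~M.~Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals III}, J. Funct. Anal. 86 (1989).

\bibitem[Se]{Se} A.~Seeger, \emph{Degenerate Fourier integral operators in the plane}, Duke Math. J. 71 (1993).

\bibitem[SS]{SS} C.~D.~Sogge and E.~M.~Stein, \emph{Averages of functions over hypersurfaces in $\R^n$}, Invent. Math. 82 (1985).

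\bibitem[Wo]{Wo} R.~Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993).

\bibitem[YC]{YC} Y.~Yomdin and G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
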